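\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Computing Euclidean Scissors Congruence K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The scissors congruence group of Euclidean $n$-space is $K_0$ of a Waldhausen category, but it has been computed only for $n\le 4$. We show that volume and Dehn invariants classify polytopes in dimension $6$, and that they classify polytopes in every dimension after multiplication by a cube. For polytopes with algebraic vertices we compute all of the $K$-groups in all dimensions.
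\end{abstract}

\section{Introduction}

Suppose that we are handed two polytopes in Euclidean space $E^n$. What must we measure in order to decide whether one can be cut up and reassembled to form the other? In the plane, area is enough. In space Dehn found a second invariant, and Sydler \cite{Syd} proved that it is the only other one. Jessen \cite{Jes} extended this to $E^4$, and there the matter has stood; see the introductions of \cite{Mal,KLMMS}.

To phrase the question algebraically, let $\cP(E^n)$ be the abelian group generated by polytopes, modulo subdivision and isometry. By Zylev's theorem, two polytopes are scissors congruent exactly when they have the same class in this group. For $1\le q\le n$ the \textsl{Dehn invariant} of a convex polytope $P$ is
$$D_q(P)=\sum_{\dim f=q}\vol_q(f)\otimes\langle f\rangle\ \in\ \R\otimes S_0(n-q).$$
Here $f$ runs over the faces of $P$, the symbol $\langle f\rangle$ denotes the solid angle of $P$ at $f$, and $S_0(r)$ is the rationalized scissors congruence group of the sphere $S^{r-1}$ modulo suspensions. Thus $D_n$ is the volume, and for $n=3$ the map $D_1$ is Dehn's original invariant. The generalized third problem of Hilbert asks whether the $D_q$ are jointly injective. Goncharov \cite{Gon} has given a conjectural refinement.

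Zakharevich \cite{Zak12} constructed a Waldhausen category whose $K_0$ is $\cP(E^n)$. We write $K_m(E^n)$ for its $K$-groups. Malkiewich \cite{Mal}, using \cite{BGMMZ}, identified these groups with the homology of the discrete isometry group with coefficients in the module of polytopes, and computed them for $n=1$. Kupers, Lemann, Malkiewich, Miller and Sroka \cite{KLMMS} related them to scissors automorphism groups, and record as open for every $n\geq2$ Zakharevich's conjecture that $K_1(E^n)=0$. Nonzero higher classes in spherical geometry were found in \cite{KKMMW}.

Our main result evaluates $K_0$ in a range of cases which includes all of dimension $6$. (Theorem \ref{thm:main} is a more precise version.)

\begin{theorem}\label{thm:real}
Let $P$ and $Q$ be polytopes in $E^n$. Let $N\ge0$ be an integer such that $2N\ge n-3$ if $n$ is odd and $2N\ge n-6$ if $n$ is even. Then $P\times[0,1]^N$ and $Q\times[0,1]^N$ are scissors congruent if and only if $D_q(P)=D_q(Q)$ for all $q$. In particular, volume and Dehn invariants classify polytopes in $E^6$ up to scissors congruence.
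\end{theorem}

We also prove that $K_1(E^2)=0$, which is the first open case of Zakharevich's conjecture. Much more can be said if we restrict the coordinates. Let $k$ be the field of real algebraic numbers, and let $K_m(E^n_k)$ be defined using polytopes and isometries with coordinates in $k$. Theorem \ref{thm:alg} computes all of these groups, and has the following consequences.

\begin{theorem}\label{thm:intro-alg}
Let $n\geq1$.
\begin{enumerate}
\item Two polytopes in $E^n$ with algebraic vertices are scissors congruent if and only if they have the same volume and Dehn invariants.
\item $K_m(E^n_k)=0$ if $m=1$, if $n=1$ and $m$ is odd, or if $n=3$ and $m$ is prime to $6$.
\item For all other $m\geq0$, both $K_m(E^n_k)$ and $K_m(E^n)$ are nonzero.
\end{enumerate}
\end{theorem}

For arbitrary real polytopes we do not settle the classification in $E^5$ or in dimensions above $6$ without the extra cube. Nor do we determine $K_1(E^n)$ for $n\ge3$.

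The traditional approach, due to Dupont and Sah \cite{Dup,DS}, leads to the homology of $O(n)$ with coefficients in $\Lambda^q\R^n$ twisted by the determinant. Because of the twist this does not look like a question of homological stability. However, the Hodge star identifies these coefficients with the untwisted $\Lambda^{n-q}\R^n$, and increasing $n$ and $q$ together then becomes ordinary stabilization. We assemble all of these groups into one commutative algebra, read a stable range off its minimal model, and compute the stable answer.

Several of the ingredients are borrowed. Bar constructions were brought into scissors congruence by Cathelineau \cite{Cat}; see also \cite{CZ}, and \cite{KKMMW} for the convolution product that we use. The idea of deducing stability from the location of cells, and of locating cells using Steinberg modules, is due to Galatius, Kupers and Randal-Williams \cite{GKRW}. The link between the twisted homology of orthogonal groups and Hochschild homology goes back to \cite{DS}, and stable computations like theorem \ref{thm:stable} are due to Djament and Vespa \cite{DV,Dja}. We use Sydler's theorem once, to improve the stable range by one step. The results over $k$ rest on work of Borel, Casselman and Garland on $S$-arithmetic groups \cite{BW}.

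Section 2 sets up two homological tools, flag complexes and minimal models. Section 3 expresses the $K$-groups and the Dehn invariants in terms of flag complexes. Section 4 constructs the algebra and derives the main theorem, and section 5 applies these results to cubes, to the plane and to algebraic polytopes. Two technical computations are postponed to section 6.

\section{Homological Preliminaries}

All groups are discrete. Complexes are graded homologically, and $M[j]$ is $M$ shifted up by $j$. The field $F$ is either $\R$ or $k$. A \textsl{Euclidean space} is a finite-dimensional $F$-vector space with a positive definite inner product; each one is isometric to some $F^n$. We write $O(n)$ for $O(n,F)$, and $M^t$ for a module $M$ twisted by the determinant. We often use the fact that a rational module has no group homology if a central element acts on it by a scalar other than $1$.

\subsection{Flag Complexes}

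\begin{definition}
Let $V$ be a Euclidean space of dimension $n$, and let $T$ be a functor from the poset of subspaces of $V$ to chain complexes. The \textsl{flag complex} of $T$ is
$$\Fl T(V)=\bigoplus_{p\ge0}\ \bigoplus_{U_0\subsetneq\cdots\subsetneq U_p=V}T(U_0)[p].$$
Its differential combines that of $T$ with the alternating sum of the maps which delete one of $U_0,\dots,U_{p-1}$. Deleting $U_0$ applies the map $T(U_0)\to T(U_1)$.
\end{definition}

Let $\delta$ be the functor with $\delta(0)=\Z$ and $\delta(U)=0$ for $U\ne0$. By the Solomon--Tits theorem $\Fl\delta(V)$ has homology only in degree $n$. This homology is the Steinberg module $\St(V)$. It is generated by apartments, one for each oriented simplicial cone, and these are additive under subdivision of cones. If we filter a general flag complex by $\dim U_0$, the graded pieces are
\begin{equation}\label{eq:graded}
\bigoplus_{\dim U=a}T(U)\otimes\Fl\delta(U^\perp)\ \simeq\ \bigoplus_{\dim U=a}T(U)\otimes\St(U^\perp)[n-a].
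\end{equation}
In particular $\Fl$ preserves quasi-isomorphisms.

We set
$$S_m(r)=H_m\big(O(r);\St(F^r)^t\otimes\Q\big).$$
This vanishes for odd $r$, since then $-1$ acts by $-1$. For $m=0$ it is the group of solid angles from the introduction \cite[Chapter 3]{Dup}, and orthogonal join makes $S_0=\bigoplus_rS_0(r)$ a commutative ring. For $F=\R$ the $S_m(r)$ are the rational reduced $K$-groups of $S^{r-1}$ \cite{Mal}.

Intuitively, $\Fl T(V)$ is the part of $T(V)$ which does not come from a proper subspace. For free functors this is literally true.

\begin{lemma}\label{lem:free}
Suppose that each element $x$ of some set is assigned a subspace $U_x\subseteq V$, and that $T(U)$ is the free abelian group on $\{x\mid U_x\subseteq U\}$. Then $\Fl T(V)\to T(V)/\sum_{U\ne V}T(U)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We may assume that there is only one $x$. If $U_x=V$ the two sides are equal. Otherwise the target is zero, and the source is the augmented chain complex of the poset of proper subspaces containing $U_x$. This poset has a least element.
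\end{proof}

We also need the following form of Gerling's classical argument.

\begin{lemma}\label{lem:gerling}
For $n\ge2$ the untwisted coinvariants $H_0(O(n);\St(\R^n))$ vanish.
\end{lemma}

\begin{proof}
Consider an oriented spherical simplex, and cut it into the cones from its incenter over its facets. Then cut each facet into the cones from its point of contact with the insphere over the faces of codimension $2$. The two pieces which contain a given face of codimension $2$ are mirror images. A reflection reverses orientation, so these two pieces cancel in the coinvariants.
\end{proof}

\subsection{Commutative Algebras}\label{sec:algebras}

Consider functors from the groupoid of Euclidean spaces to complexes over a field of characteristic $0$. These have a convolution product
$$(X*X')(V)=\bigoplus_{U\subseteq V}X(U)\otimes X'(U^\perp).$$
By Shapiro's lemma and the K\"unneth theorem, the homotopy colimit
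$$X\longmapsto\bigoplus_nC_*(O(n);X(F^n))$$
takes convolution to tensor product. It therefore takes commutative algebras to $E_\infty$-algebras, and it commutes with bar constructions. As we are in characteristic $0$, we may replace $E_\infty$-algebras by commutative differential graded algebras. Tensor products over such algebras are always derived. We write $\pi_*$ for their homology, and $\Sym$ for the free graded-commutative algebra.

\begin{lemma}\label{lem:minimal}
Let $B=\bigoplus_{q,r\ge0}B(q,r)$ be a commutative differential graded $\R$-algebra with two extra gradings, such that $B(0,0)\simeq\R$. Then $B$ is quasi-isomorphic to an algebra $(\Sym G,d)$ with $G(0,0)=0$ and $dG\subseteq\Sym^{\ge2}G$. Moreover $\pi_*(\R\otimes_B\R)\cong\Sym(G[1])$.
\end{lemma}

\begin{proof}
This is Sullivan's construction \cite{FHT}, carried out by induction on $q+r$. We take $G(q,r)$ to be the homology, in bidegree $(q,r)$, of the cone of the map to $B$ from the algebra on the earlier generators. For the last claim, $B\otimes_{B\otimes B}B$ is modeled by $\Sym(G\oplus sG)$, where $s$ is a derivation of degree $1$ and $d(sg)=-s(dg)$. Setting $G=0$ gives a model for $\R\otimes_B\R$, and its differential vanishes because $dg$ is decomposable.
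\end{proof}

\section{Euclidean Scissors Congruence}

Let $V=F^n$ with $n\ge1$, and let $\Pt(V)$ be the abelian group generated by the polytopes in $V$ modulo subdivision. The \textsl{tuple complex} of $V$ is the chain complex on tuples $(x_0,\dots,x_p)$ of points of $V$, modulo the tuples which lie in an affine hyperplane. We start from three known results.

\begin{theorem}\label{thm:known}\
\begin{enumerate}
\item \cite{Mal,BGMMZ} The $m$-th integral homology group of the spectrum $K(E^n_F)$ is $H_m(V\rtimes O(n);\Pt(V))$.
\item \cite[Chapters 2 and 3]{Dup} The tuple complex has homology only in degree $n$, where it is $\Pt(V)^t$.
\item \cite{JT,Sah} For $F=\R$, an element of the translation coinvariants $\Pt(V)_V$ is zero if all of its Hadwiger invariants vanish.
\end{enumerate}
\end{theorem}

Recall that there is one Hadwiger invariant for each flag $U_q\subset\cdots\subset U_n=V$ with $\dim U_i=i$ and $q\geq1$. It is the signed sum of $\vol_q(f_q)$ over the chains of faces $f_q\subset\cdots\subset f_n$ parallel to the flag. The references for (1) use the assembler model of $K$-theory, which agrees with the Waldhausen model by \cite{Zak17}.

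Parts (1) and (2) are usually stated for $F=\R$, so we explain why they hold over $k$. If no isometries are allowed, the $K$-theory spectrum is a filtered colimit of wedges of sphere spectra, one wedge for each finite collection of polytopes with disjoint interiors. Its homology is therefore $\Pt(V)$, in degree $0$. Allowing the isometries amounts to taking homotopy orbits \cite{BGMMZ}, and this gives (1).

For (2) we use the following \textsl{transfer principle}. Suppose that a chain with coordinates in $k$ bounds a chain with coordinates in $\R$. This is witnessed by a real solution of finitely many polynomial equations and inequalities with coefficients in $k$. By Tarski's theorem there is a solution in $k$, so the chain already bounds over $k$. Since $\Pt(k^n)\subseteq\Pt(\R^n)$, this gives (2). The same principle applies to group homology with coefficients in the tuple complex or in $\Fl\delta$.

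The next proposition is essentially Dupont's analysis of the translation subgroup \cite[Chapter 4]{Dup}, read in all degrees.

\begin{proposition}\label{prop:K}
There are isomorphisms
$$K_m(E^n_F)\cong\bigoplus_{q\ge1}H_{m+n-q}\big(O(n);\Fl\Lambda^q_\Q(V)^t\big),\qquad \Pt(V)_V\cong\bigoplus_{q\ge1}H_{n-q}\big(\Fl\Lambda^q_\Q(V)\big)^t.$$
Dilation by a positive integer $\lambda$ acts on the $q$-th summands by $\lambda^q$. The map $K_m(E^n_k)\to K_m(E^n)$ is injective.
\end{proposition}

\begin{proof}
Let $C(U)$ be the bar complex of the additive group $U$, so that $C_p(U)=\Z[U^p]$. Translations act freely on the tuple complex, and the quotient is $C(V)/\sum_{U\ne V}C(U)$. By lemma \ref{lem:free} this is quasi-isomorphic to $\Fl C(V)$. The formula
$$[v_1|\cdots|v_q]\mapsto v_1\wedge\cdots\wedge v_q/q!$$
defines a natural quasi-isomorphism $C(U)\to\Z\oplus\bigoplus_{q\ge1}\Lambda^q_\Q U[q]$. The flag complex of the constant functor $\Z$ is acyclic, again by lemma \ref{lem:free}.

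Together with theorem \ref{thm:known}(2), this computes $H_*(V;\Pt(V))$ and $H_*(V\rtimes O(n);\Pt(V))$. The latter groups are rational. So the connective spectrum $K(E^n_F)$ is rational, and its homotopy agrees with its homology. The claim about dilations is clear, and the last claim follows from the transfer principle.
\end{proof}

We call the $q$-th summand the part of \textsl{weight} $q$, and write $\cP_q(E^n_F)$ for the weight $q$ part of $K_0$. It vanishes unless $q\le n$. It also vanishes when $n-q$ is odd, because $-1\in O(n)$ acts on $\Fl\Lambda^q_\Q(V)^t$ by $(-1)^{n+q}$.

Since $\Lambda^q_FU=0$ when $\dim U<q$, the complex $\Fl\Lambda_F^q(V)$ stops in degree $n-q$. Projecting to the piece $a=q$ of \eqref{eq:graded} gives a map
$$h_q:\Pt(V)_V\longrightarrow H_{n-q}\big(\Fl\Lambda^q_F(V)\big)^t\subseteq\bigoplus_{\dim U=q}\big(\Lambda^q_FU\otimes\St(U^\perp)\big)^t.$$

\begin{lemma}\label{lem:dehn}
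Up to a sign depending only on $n$ and $q$, the coordinates of $h_q$ are the Hadwiger invariants, and the map $\cP(E^n_F)\to F\otimes S_0(n-q)$ which $h_q$ induces on $O(n)$-coinvariants is $D_q$. In particular, $D_q$ vanishes on all weights other than $q$.
\end{lemma}

\begin{proof}
An $n$-simplex $f_n$ is a cycle in $C(V)/\sum_{U\neq V}C(U)$. To lift it to $\Fl C(V)$, consider all chains of faces $f_a\subset\cdots\subset f_n$ with $\dim f_i=i$, for all $a$. Let $U_i$ be the direction of $f_i$, place $f_a\in C_a(U_a)$ at the flag $U_a\subset\cdots\subset U_n$, and add these terms with the usual signs. The result is a cycle: the terms deleting a middle subspace cancel in pairs, and those deleting $U_a$ cancel the boundary of $f_{a+1}$.

The image of this cycle in $\Fl\Lambda^q_F(V)$ consists of the terms with $a=q$, with $f_q$ replaced by its oriented volume. This gives the Hadwiger invariants. The terms with a fixed $f_q$ add up to the volume of $f_q$ tensored with the apartment of the solid angle at $f_q$. This gives $D_q$.
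\end{proof}

For the purposes of $K_0$ we may use real exterior powers in place of rational ones. This is also known \cite[Chapter 4]{Dup}, but the proof is short.

\begin{lemma}\label{lem:linear}
Let $F=\R$ and $1\le q\le n$. Then $\Fl\Lambda^q_\R(V)$ has homology only in degree $n-q$, and the map $H_{n-q}(\Fl\Lambda^q_\Q(V))\to H_{n-q}(\Fl\Lambda^q_\R(V))$ is an isomorphism.
\end{lemma}

\begin{proof}
In degree $p$ the functor $U\mapsto C(U)^{\otimes q}$ is a sum of copies of $\Z[U^p]$. Fewer than $n$ vectors cannot span $V$, so by lemma \ref{lem:free} its flag complex has no homology below degree $n$. Let $T(U)$ be the $q$-th tensor power of $U$ over $\Q$. Up to quasi-isomorphism $T[q]$ is a summand of $C^{\otimes q}$, so $\Fl T(V)$ has no homology below degree $n-q$.

Now $\Fl T(V)$ is a bounded complex of free modules over $A=\R\otimes_\Q\cdots\otimes_\Q\R$, and $\Fl T(V)\otimes_A\R$ is the flag complex of the $q$-th tensor power over $\R$. Hence this complex also has no homology below degree $n-q$, and the map between the two is surjective on $H_{n-q}$. Passing to the alternating summands gives the vanishing and the surjectivity. Injectivity is theorem \ref{thm:known}(3), by lemma \ref{lem:dehn}.
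\end{proof}

\section{Algebra Structure}\label{sec:algebra}

In this section $F=\R$, and exterior powers are taken over $\R$. We can now state the main theorem in full. The Dehn invariants of three-dimensional polytopes form a real subspace of $\R\otimes S_0(2)$. Fix a complement $L$ to this subspace, and let $(L)$ be the ideal that it generates in the ring $\R\otimes S_0$.

\begin{theorem}\label{thm:main}
Suppose that $1\le q\le n\le 3q$. Then $D_q$ induces an isomorphism from $\cP_q(E^n)$ onto the part of $(\R\otimes S_0)/(L)$ in grading $n-q$. In particular, $D_q$ is injective on $\cP_q(E^n)$.
\end{theorem}

To prove this we treat all $n$ and $q$ at once. The functor $\Lambda(V)=\bigoplus_r\Lambda^rV[-r]$ satisfies $\Lambda(U)\otimes\Lambda(U^\perp)\cong\Lambda(V)$, so it is a commutative algebra for convolution.

\begin{definition}
Let $B$ be the homotopy colimit of $\Lambda$, bigraded by
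$$B(q,r)=C_*\big(O(q+r);\Lambda^r\R^{q+r}\big)[-r].$$
Let $\Theta=\bigoplus_rB(0,r)$, and define
$$\Pi=B\otimes_\Theta\R,\qquad H=\R\otimes_\Theta\R.$$
Let $\sigma$ be the class of $1$ in $\pi_0B(1,0)=\R$. Let $\epsilon:B\to\R$ be the algebra map which kills $B(q,r)$ for $r>0$, and which maps $B(q,0)$ to $H_0(O(q);\R)=\R$. Thus $\epsilon(\sigma)=1$. We write $D:\Pi\to H$ for the algebra map induced by $\epsilon$.
\end{definition}

One should think of $\Pi$ as the ring of Euclidean polytopes, of $H$ as the ring of solid angles, and of $\sigma$ as the unit interval.

\begin{lemma}\label{lem:identify}
Let $n=q+r$ and $V=\R^n$.
\begin{enumerate}
\item We have $\pi_mH(r)=\R\otimes S_m(r)$.
\item For $q\ge1$ the complex $\Pi(q,r)$ has no homology in negative degrees, and $\pi_0\Pi(q,r)=\cP_q(E^n)$. On this group $D=\pm D_q$.
\item For the augmentation $B\to B(0,0)=\R$ we have $(\R\otimes_B\R)(q,r)\simeq C_*\big(O(n);\St(V)\otimes\Lambda^rV\big)[q]$.
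\end{enumerate}
\end{lemma}

\begin{proof}
We form the normalized bar constructions before taking homotopy colimits. A flag $U_0\subsetneq\cdots\subsetneq U_p=V$ is the same thing as an orthogonal decomposition $V=U_0\oplus W_1\oplus\cdots\oplus W_p$ with all $W_i\ne0$. In the bar construction for $\Pi(q,r)$, such a flag contributes
$$\Lambda^{\dim U_0-q}U_0\otimes\Lambda^{\mathrm{top}}W_1\otimes\cdots\otimes\Lambda^{\mathrm{top}}W_p\,[p-r]\ \cong\ \Lambda^qU_0\otimes\Lambda^nV\,[p-r].$$
The isomorphism is contraction with $\Lambda^{\mathrm{top}}U_0$, and under it multiplication by $\Lambda^{\mathrm{top}}W_1$ becomes the inclusion $\Lambda^qU_0\to\Lambda^qU_1$. Hence
$$\Pi(q,r)\simeq C_*\big(O(n);\Fl\Lambda^q(V)^t\big)[-r].$$
The map $D$ discards the flags with $\dim U_0>q$. So (2) follows from lemmas \ref{lem:dehn} and \ref{lem:linear}.

In the other two bar constructions $U_0=0$. For $H(r)$ we obtain $\Fl\delta(\R^r)^t\otimes\R[-r]$, which gives (1). The shuffle product on this complex is the orthogonal join of apartments. For $\R\otimes_B\R$ we have $\bigotimes_i\Lambda(W_i)=\Lambda(V)$, so we obtain $\Fl\delta(V)\otimes\Lambda(V)$, which gives (3).
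\end{proof}

From now on we replace $B$ by its minimal model $\Sym G$. We write $G(q,r)_j$ for the generators of homological degree $j$. Then $\Theta$ is the subalgebra on the generators with $q=0$, and $\Pi$ is the quotient of $B$ by these generators.

\begin{lemma}\label{lem:cells}
We have $G(1,0)=\R\sigma$, and $G(q,r)=0$ for odd $r$. In general $G(q,r)$ lies in degrees $\ge q-1$. If $q\ge2$ then $G(q,0)$ lies in degrees $\ge q$.
\end{lemma}

\begin{proof}
The first claim holds because $B(1,0)\simeq\R$. By lemma \ref{lem:minimal}, $G[1]$ is a summand of $\pi_*(\R\otimes_B\R)$, which is described by lemma \ref{lem:identify}(3). In bidegree $(q,r)$ it lies in degrees $\ge q$. It vanishes for odd $r$, since then $-1$ acts by $-1$. For $r=0$ and $q\ge2$ it vanishes in degree $q$ by lemma \ref{lem:gerling}.
\end{proof}

\begin{proposition}\label{prop:stability}
If $q\ge1$ and $2q\ge r$ then $\sigma:\pi_0\Pi(q,r)\to\pi_0\Pi(q+1,r)$ is an isomorphism.
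\end{proposition}

\begin{proof}
We may assume that $r$ is even. As $\sigma$ is a polynomial generator with $d\sigma=0$, there is an exact sequence of complexes
$$0\longrightarrow\Pi(q,r)\xrightarrow{\ \sigma\ }\Pi(q+1,r)\longrightarrow(\Pi/\sigma)(q+1,r)\longrightarrow0.$$
Define the \textsl{excess} of an element of bidegree $(a,b)$ and homological degree $j$ to be $j-a+b/2$. Excess is additive on products. By lemma \ref{lem:cells}, every generator other than $\sigma$ has excess $\ge0$, and those with $b\ge4$ have excess $\ge1$. So $(\Pi/\sigma)(q+1,r)$ is concentrated in degrees $\ge q+1-r/2$. If $2q>r$ this bound is at least $2$, and we are done.

Suppose that $2q=r$. The bound is now $1$, so it suffices to show that every monomial of degree $1$ in $(\Pi/\sigma)(q+1,r)$ lifts to a cycle of $\Pi$. Such a monomial has excess $0$, and hence so does each of its factors. All generators of $\Pi$ have nonnegative degree. By lemma \ref{lem:cells}, those of excess $0$ and degree at most $1$ lie in $G(1,2)_0$ or $G(2,2)_1$. We claim that all of these are cycles of $\Pi$.

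The complex $\Pi(1,2)=G(1,2)$ has no decomposable elements, so its differential is zero and $G(1,2)_0=\cP_1(E^3)$. Now let $y\in G(2,2)_1$. As $dy$ is decomposable in $\Pi$, we have $dy=\sigma x$ for some $x\in G(1,2)_0$. Then $D(x)=D(\sigma x)=0$ in $\pi_0H$. Sydler's theorem \cite{Syd} says that $D_1$ is injective on $\cP_1(E^3)$. So $x=0$, and $y$ is a cycle.
\end{proof}

Let $B^\st=B/(\sigma-1)$ and $\Pi^\st=\Pi/(\sigma-1)=B^\st\otimes_\Theta\R$. These algebras are graded by $r$, and their homology is the colimit over $q$ of the homology of $B$ and of $\Pi$. Thus
$$\pi_jB^\st(r)=H_{j+r}(O_\infty;\Lambda^r\R^\infty),\qquad O_\infty=\bigcup_nO(n).$$
Write $\Omega^j$ for the K\"ahler $j$-forms of $\R$ over $\Q$.

\begin{theorem}\label{thm:stable}
There is an isomorphism of algebras
$$\pi_*B^\st\cong H_*(O_\infty;\R)\otimes_\R\Sym_\R\Big(\bigoplus_{j\ \mathrm{odd}}\Omega^j[j-2]\Big),$$
where $H_*(O_\infty;\R)$ lies in grading $r=0$ and each $\Omega^j$ lies in grading $r=2$.
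\end{theorem}

This computation is independent of everything above, and we postpone it to section \ref{sec:stable}. Its point is that the only generators outside positive degrees are those in $\Omega^1[-1]$. Granting this, we can finish the argument.

\begin{proof}[Proof of theorem \ref{thm:main}]
Put $r=n-q$, so that $2q\ge r$. By proposition \ref{prop:stability} we have $\cP_q(E^n)\cong\pi_0\Pi^\st(r)$. Since $D(\sigma)=1$, the map $D$ factors through $\Pi^\st$. So we must show that $\pi_0\Pi^\st\to(\pi_0H)/(L)$ is an isomorphism.

As $\Theta(1)\simeq0$, we have $\pi_0H(2)=\pi_{-1}\Theta(2)=G(0,2)_{-1}$. We may therefore regard $L$ as a space of generators of $\Theta$, and these are cycles. The complex $\Pi^\st(2)$ is the cone of $B^\st(0)\otimes\Theta(2)\to B^\st(2)$, so there is an exact sequence
$$\pi_0\Pi^\st(2)\xrightarrow{\ D\ }\pi_{-1}\Theta(2)\longrightarrow\pi_{-1}B^\st(2)\longrightarrow\pi_{-1}\Pi^\st(2)=0.$$
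The first group is $\cP_1(E^3)$, by proposition \ref{prop:stability}. Thus, by its definition, $L$ maps isomorphically onto $\pi_{-1}B^\st(2)=\Omega^1$.

Now set
$$B'=B^\st\otimes_{\Sym L}\R,\qquad\Theta'=\Theta\otimes_{\Sym L}\R,\qquad H'=\R\otimes_{\Theta'}\R\simeq H\otimes_{\Sym(L[1])}\R.$$
Since $H$ is connective and $L[1]$ lies in degree $0$, the algebra $H'$ is connective and $\pi_0H'=(\pi_0H)/(L)$. By theorem \ref{thm:stable}, $\pi_*B^\st$ is a free module over $\Sym L$, with a basis consisting of $1$ and elements of positive degree. Hence the fiber $\Phi$ of the map $B'\to\R$ induced by $\epsilon$ has homology only in positive degrees.

The composite $\Pi^\st\to H\to H'$ is the map $B'\otimes_{\Theta'}\R\to\R\otimes_{\Theta'}\R$, whose fiber is $\Phi\otimes_{\Theta'}\R$. Filter $\Phi$ by the grading $r$. The algebra $\Theta'$ acts on the graded pieces $\Phi(r)$ through its augmentation. So $\Phi\otimes_{\Theta'}\R$ has a filtration, finite in each grading, with graded pieces $\Phi(r)\otimes H'$. These have homology only in positive degrees. Therefore $\pi_0\Pi^\st\to\pi_0H'$ is an isomorphism.
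\end{proof}

\section{Examples}

\subsection{Six-Dimensional Space}

We have $\cP(E^6)=\cP_2\oplus\cP_4\oplus\cP_6$, and all three weights satisfy $3q\ge6$. So theorem \ref{thm:main} computes the whole group:
$$K_0(E^6)\ \cong\ \R\ \oplus\ \frac{\R\otimes S_0(2)}{L}\ \oplus\ \frac{\R\otimes S_0(4)}{L\cdot S_0(2)}.$$
The three components are induced by the volume, by $D_4$ and by $D_2$.

\subsection{Products with Cubes}

Multiplication by $[0,1]^N$ defines a homomorphism $\cP(E^n)\to\cP(E^{n+N})$. For a positive integer $\lambda$, the dilate $\lambda(P\times[0,1]^N)$ consists of $\lambda^N$ translates of $\lambda P\times[0,1]^N$. So this homomorphism raises weights by $N$. We also have
$$D_{q+N}(P\times[0,1]^N)=D_q(P).$$
Indeed, consider a face $f\times f'$ in which $f'$ is a proper face of the cube. Its solid angle has a half-line as an orthogonal factor, so twice this angle is a suspension and it vanishes in $S_0$. The remaining faces give $D_q(P)$.

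\begin{proof}[Proof of theorem \ref{thm:real}]
The ``only if'' direction follows from the formula above. Conversely, suppose that $P$ and $Q$ have the same invariants, and let $x$ be the weight $q$ component of $[P]-[Q]$. We may assume that $q\geq1$ and $q\equiv n\pmod2$. The hypothesis on $N$ then gives $3(q+N)\ge n+N$. The element $x\times[0,1]^N$ has weight $q+N$ and is killed by $D_{q+N}$, so it is zero by theorem \ref{thm:main}. Thus the two products have the same class, and they are scissors congruent by Zylev's theorem.
\end{proof}

\subsection{The Plane}

\begin{theorem}
$K_1(E^2)=0$.
\end{theorem}

\begin{proof}
Let $V=\R^2$. The complex $\Fl\Lambda^q_\Q(V)$ is $\bigoplus_\ell\Lambda^q_\Q\ell\to\Lambda^q_\Q V$, where $\ell$ runs over the lines in $V$. The reflection in $\ell$ is central in the stabilizer of $\ell$ and acts on $(\Lambda_\Q^q\ell)^t$ by $-1$, so the lines contribute no homology. Odd weights also contribute nothing. So proposition \ref{prop:K} gives $K_1(E^2)=H_1(O(2);(\Lambda^2_\Q V)^t)$, as was observed in \cite{KLMMS}. On the other hand $H_1(O(2);(\Lambda^2_\R V)^t)=H_1(O(2);\R)=0$. It therefore suffices to prove that
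$$H_1(SO(2);V\otimes_\Q V)\longrightarrow H_1(SO(2);V\otimes_\R V)$$
is injective.

Identify $V$ with $\C$. The ring $\C\otimes_\Q\C$ is a product of two factors, according to whether $i\otimes1$ equals $1\otimes i$ or its negative. The rotation $i$ acts on the first by $-1$, so it has no homology. Conjugating the second variable identifies the second factor with $\C\otimes_{\Q(i)}\C$. Here $u\in SO(2)$ acts by $u\otimes u^{-1}$, and the map to the corresponding factor of $V\otimes_\R V$ is multiplication.

Since $SO(2)$ generates $\C$, and homology commutes with filtered colimits, we may replace $SO(2)$ by a finitely generated subgroup $\Gamma$ and $\C$ by the field $E=\Q(i)(\Gamma)$. The ring $E\otimes_{\Q(i)}E$ is regular and noetherian. The elements $u\otimes u^{-1}-1$ for $u\in\Gamma$ generate the kernel $\mathfrak m$ of multiplication, and they annihilate the homology. So we may localize at $\mathfrak m$, after which the torsion of $\Gamma$ acts trivially.

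The homology is now the Koszul homology of a generating set for the maximal ideal of a regular local ring. After an invertible change of generators, this set is a regular sequence followed by zeros. Hence $H_1$ injects into $H_1$ with coefficients in the residue field $E$.
\end{proof}

\subsection{Algebraic Polytopes}

In this subsection $F=k$. For a Euclidean space $U$, let $I_q(U)$ be the $SO(U)$-coinvariants of $\Lambda^q_\Q U$. Write $H_j(SO(a);\Q)^\pm$ for the eigenspaces of conjugation by a reflection. For $a,r\ge1$ define
$$Y_m(r)=H_{m+r-1}(SO(r);\Q)^-,\qquad Z_m(a)=\bigoplus_{s\ge1}I_{as}(k^a)\otimes H_{m-a(s-1)}(SO(a);\Q)^{(-1)^{s-1}}.$$
Everything appearing here is known explicitly, and is described in section \ref{sec:number}.

\begin{theorem}\label{thm:alg}
For $n,r\ge1$ there are isomorphisms of graded vector spaces
$$K_*(E^n_k)\cong\bigoplus_{a=1}^nZ_*(a)\otimes S_*(n-a),\qquad S_*(r)\cong\bigoplus_{r_1+\cdots+r_p=r}Y_*(r_1)\otimes\cdots\otimes Y_*(r_p).$$
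In degree $0$ the first isomorphism is $(\pm D_a)_a:\cP(E^n_k)\to\bigoplus_{a=1}^nk\otimes S_0(n-a)$.
\end{theorem}

We prove this in section \ref{sec:number}, and here deduce the statement from the introduction.

\begin{proof}[Proof of theorem \ref{thm:intro-alg}]
By the transfer principle, the group $S_0(r)$ over $k$ injects into the one over $\R$. So two algebraic polytopes with the same real invariants have the same invariants over $k$. By theorem \ref{thm:alg} they have the same class in $\cP(E^n_k)$, and hence in $\cP(E^n)$. This proves (1).

The group $H_j(SO(2);\Q)=\Lambda^j(SO(2)\otimes\Q)$ is nonzero for every $j\geq0$, and a reflection acts on it by $(-1)^j$. For $a\ge3$ we use lemma \ref{lem:forms}. It shows that $H_1(SO(a);\Q)=0$, that $H_*(SO(a);\Q)^-$ vanishes in degree $a$ (and entirely if $a$ is odd), and that $H_j(SO(3);\Q)\neq0$ exactly when $3\mid j$. All of the $I_{as}(k^a)$ are nonzero, by lemma \ref{lem:I}. Consequently $Y_1(r)=Z_1(a)=0$ for all $r$ and $a$, and $Y_*(r)=0$ for odd $r$. Moreover, for $m\geq0$,
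\begin{itemize}
\item $Y_m(2)$ and $Z_m(1)$ are nonzero exactly when $m$ is even,
\item $Z_m(2)$ is nonzero exactly when $m\ne1$, and
\item $Z_m(3)$ is nonzero exactly when $3\mid m$.
\end{itemize}

Thus $K_1(E^n_k)=0$ for all $n$. For $n=1$ the answer is $Z_*(1)$, and for $n=3$ it is $Z_*(3)\oplus(Z_*(1)\otimes Y_*(2))$. This settles these two dimensions and proves (2). For even $n$, the summand $Z_m(2)\otimes Y_0(2)\otimes\cdots\otimes Y_0(2)$ is nonzero whenever $m\ne1$. For odd $n\ge5$ we use $Z_m(1)$ if $m$ is even and $Z_3(3)\otimes Y_{m-3}(2)$ if $m\ge3$ is odd, again tensored with copies of $Y_0(2)$. Finally, $K_m(E^n_k)$ injects into $K_m(E^n)$ by proposition \ref{prop:K}.
\end{proof}

\section{Proofs of theorems \ref{thm:stable} and \ref{thm:alg}}

Two computations remain. Both concern only the homology of orthogonal groups, and they are independent of one another.

\subsection{Stable homology}\label{sec:stable}

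Let $V=\R^\infty$. We begin with tensor powers over $\Q$, where the answer is as simple as possible. Let $W_r$ be the direct sum, over all partitions $\mu$ of $\{1,\dots,r\}$ into pairs, of the tensor product over $\Q$ of one copy of $\R$ for each pair. In particular $W_r=0$ for odd $r$. Define
$$c:V^{\otimes_\Q r}\longrightarrow W_r,\qquad v_1\otimes\cdots\otimes v_r\longmapsto\sum_\mu\bigotimes_{\{i,j\}\in\mu}\langle v_i,v_j\rangle.$$

\begin{lemma}\label{lem:wick}
If $O_\infty$ acts trivially on $W_r$, then $c$ induces an isomorphism on $H_*(O_\infty;-)$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the nerve of the group $V^r$. A $p$-simplex of $\mathcal X$ is a family of $pr$ vectors, and its Gram matrix lies in the space $\mathcal Y_p$ of real symmetric $pr\times pr$ matrices. The faces and degeneracies of $\mathcal X$ act on these families by integer matrices. So $\mathcal Y$ is a simplicial vector space, and the Gram matrix is an $O_\infty$-invariant simplicial map $\mathcal X\to\mathcal Y$. Its image is the set $\mathcal Y^+$ of positive semidefinite matrices.

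By Witt's theorem the fibers of $\mathcal X_p\to\mathcal Y_p^+$ are the orbits of $O_\infty$. Each stabilizer is conjugate to the copy of $O_\infty$ fixing the first few coordinates. The inclusion of this copy is a homology isomorphism, since on each $O(n)$ it is conjugate to the standard inclusion. Hence $\mathcal X_{hO_\infty}\to BO_\infty\times\mathcal Y^+$ is a homology equivalence.

Next, $\mathcal Y^+$ is a connected simplicial monoid which is commutative and cancellative, and its levelwise group completion is $\mathcal Y$. For such monoids group completion does not change the classifying space. As $\mathcal Y^+$ is connected, it follows that $\mathcal Y^+\to\mathcal Y$ is a weak equivalence.

Now $\mathcal Y$ is a product of blocks $\mathcal Y^{ij}$, for $1\le i\le j\le r$. For $i<j$ the block is the levelwise tensor square, over $\R$, of the nerve of $\R$. By the Eilenberg--Zilber theorem it is a $K(\R,2)$. Up to sign, the map $\mathcal X\to\mathcal Y^{ij}$ represents the cup product, under the inner product, of the $i$-th and $j$-th tautological classes in $H^1(\mathcal X;V)$. The block $\mathcal Y^{ii}$ is the symmetric part of the same tensor square. It is contractible, because the swap acts on $\pi_2$ by $-1$. Thus
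$$H_*(\mathcal X;\Q)=\bigotimes_{i=1}^r\Lambda^*_\Q V,\qquad H_*(\mathcal Y;\Q)=\bigotimes_{i<j}\Sym_\Q(\R[2]).$$

The group $(\Q^\times)^r$ acts on $\mathcal X$ and $\mathcal Y$ by scaling, compatibly with all of the maps above. The parts of weight $(1,\dots,1)$ in these two homologies are $V^{\otimes_\Q r}$ and $W_r$, both in degree $r$. By the description of the cup products, the map between them is $c$, up to a sign on each summand. So in this weight the homotopy orbit spectral sequences of $\mathcal X$ and $\mathcal Y$ each consist of a single row. The map on abutments is an isomorphism, and the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:stable}]
Let $\mathcal K\to\R$ be a free resolution of $\R$ over $\R\otimes_\Q\R$. For a Euclidean space $U$ we form $\tilde U=U\otimes_\R\mathcal K$ using the first action of $\R$, and regard it as a complex of real vector spaces using the second. Then $\tilde U\to U$ is a natural quasi-isomorphism, and each term of $\tilde U$ is a sum of copies of $U\otimes_\Q\R$.

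Put $J=\mathcal K\otimes_{\R\otimes\R}\mathcal K$. There is a pairing
$$\tilde U\otimes_\R\tilde U\longrightarrow J,\qquad(v\otimes a)\otimes(w\otimes b)\longmapsto\langle v,w\rangle\,(a\otimes b),$$
where the inner product acts through the first copy of $\R$. Summing over partitions into pairs, we get a map of complexes
$$\tilde V^{\otimes_\R r}\longrightarrow\bigoplus_\mu J^{\otimes_\R\mu}$$
which is equivariant for the symmetric group. In each degree it is a direct sum of copies of $c\otimes_\Q\R$. So by lemma \ref{lem:wick} it induces an isomorphism on $O_\infty$-homology.

Let $J^-$ be the summand of $J$ on which the swap acts by $-1$. Taking the alternating summands for all $r$ gives a map
$$w:\Sym_\R(\tilde V[-1])\longrightarrow\Sym_\R(J^-[-2]),\qquad x_1\cdots x_r\longmapsto\sum_\mu\pm\prod_{\{i,j\}\in\mu}\langle x_i,x_j\rangle,$$
which is again an isomorphism on $O_\infty$-homology. Its source is quasi-isomorphic to $\Lambda(V)$. If $x$ and $x'$ come from orthogonal subspaces then $w(xx')=w(x)w(x')$. So on finite-dimensional spaces $w$ is a map of convolution algebras, and it induces an isomorphism of algebras
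$$\pi_*B^\st\cong H_*(O_\infty;\R)\otimes_\R\Sym_\R\big(H_*(J^-)[-2]\big).$$

It remains to find $H_*(J^-)$. The field $\R$ is a filtered colimit of smooth $\Q$-algebras, so $H_j(J)=\mathrm{Tor}_j^{\R\otimes\R}(\R,\R)=\Omega^j$ by the Hochschild--Kostant--Rosenberg theorem. The swap acts on $\mathrm{Tor}$ as an algebra automorphism. It acts on $\mathrm{Tor}_1$ by $-1$, since for a Koszul resolution $\mathrm{Tor}_1$ is generated by classes of the form $e\otimes1-1\otimes e$. So it acts on $\Omega^j$ by $(-1)^j$, and $H_*(J^-)$ consists of the forms of odd degree.
\end{proof}

\subsection{Orthogonal groups over number fields}\label{sec:number}

In this subsection $F=k$, and $k'$ ranges over the number fields contained in $k$. Let $\Spin(a)$ be the spin group of a sum of $a$ squares. It is anisotropic over $k'$, as $k'\subset\R$. Since $k$ is real closed, $\Spin(a,k)\to SO(a)$ is surjective with finite kernel. So the homology of $SO(a)$ with rational coefficient modules is the colimit of that of the groups $\Spin(a,k')$. We use the following known result.

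\begin{theorem}[{\cite[Chapter XIII]{BW}; see also \cite{BY}}]\label{thm:borel}
Let $a\ge3$, and let $M$ be a finite-dimensional complex representation of the Lie group $\Spin(a,k'\otimes\R)$. Then restriction
$$H^*_{\mathrm{cont}}(\Spin(a,k'\otimes\R);M)\longrightarrow H^*(\Spin(a,k');M)$$
is an isomorphism. In particular, both sides vanish if $M$ is irreducible and nontrivial.
\end{theorem}

For the reader's convenience we recall how this follows from the $S$-arithmetic case. For $a=4$ one treats the two simple factors separately. The $S$-arithmetic subgroups are cocompact, so their cohomology decomposes over automorphic representations. By strong approximation, a nontrivial automorphic representation is nontrivial at every isotropic finite place. By Casselman's theorem such a local component has no cohomology below the local rank. So in degrees below the number of isotropic finite places in $S$ only the trivial representation contributes, and we let $S$ grow. The last sentence of the theorem is Wigner's lemma.

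\begin{lemma}\label{lem:I}
Let $U$ be a Euclidean space of dimension $a\ge1$, and let $q\ge1$.
\begin{enumerate}
\item The map $\Lambda^q_\Q U\to I_q(U)$ induces an isomorphism on $H_*(SO(U);-)$.
\item $I_q(U)\ne0$ if and only if $q=as$ for an integer $s$, and then a reflection acts by $(-1)^s$. Moreover $I_a(U)=\Lambda^a_kU$.
\item If $U'\subsetneq U$ then $\Lambda^q_\Q U'\to I_q(U)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Lambda^q_\Q(k'^a)\otimes\C=\Lambda^q(\bigoplus_\tau\C^a)$, where $\tau$ runs over the embeddings $k'\to\C$. This is a completely reducible representation of $\prod_\tau SO(a,\C)$, in which $\Spin(a,k')$ has Zariski dense image. Its nontrivial irreducible summands have no homology. For $a\ge3$ this is theorem \ref{thm:borel}; for $a=2$ they are nontrivial characters of an abelian group; and for $a=1$ there are none. Passing to the colimit over $k'$ gives (1).

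The invariant functionals have as a basis the products $\det_{\tau_1}\wedge\cdots\wedge\det_{\tau_s}$, where $\tau_1,\dots,\tau_s$ are distinct embeddings and $as=q$. Every embedding of $k'$ extends to $k$, so the coinvariants over $k'$ inject into $I_q(U)$. This gives (2). Each $\det_\tau$ vanishes on a proper subspace, which gives (3).
\end{proof}

For a complex quadratic space $W$, let $X(W)$ be the space of positive definite real forms of $W$. It is the symmetric space of $SO(W)$, and its invariant differential forms are the real cohomology of the compact group $SO(a,\R)$, where $a=\dim W$. They form an exterior algebra on generators of degrees
$$3,\ 7,\ \dots,\ 4\lfloor(a-1)/2\rfloor-1,$$
together with a generator $e$ of degree $a-1$ when $a$ is even. A reflection negates $e$ and fixes the other generators.

\begin{lemma}\label{lem:forms}
For $a\ge3$, the homology $H_*(SO(a);\R)$ is the increasing union over $k'$ of the duals of the algebras of invariant forms on $\prod_\tau X(k'^a\otimes_\tau\C)$. Here $\tau$ runs over the complex places of $k'$.
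\end{lemma}

\begin{proof}
At the real places of $k'$ the group is compact. So theorem \ref{thm:borel} and van Est's theorem identify $H^*(\Spin(a,k');\R)$ with the stated algebra of forms. Every complex place of $k'$ extends to any larger number field. Hence the transition maps are surjective on cohomology and injective on homology.
\end{proof}

Note that $k'$ can have arbitrarily many complex places. The remaining point is that the classes in $Y_*(r)$ survive to $S_*(r)$. For $V=k^r$, the term $p=1$ of $\Fl\delta(V)$ is a subcomplex $\Z[1]$, and its inclusion induces a map
$$Y_m(r)=H_{m+r-1}(O(r);\Q^t)\longrightarrow S_m(r).$$

\begin{lemma}\label{lem:survive}
This map is injective.
\end{lemma}

\begin{proof}
We may assume that $r$ is even. The quotient of $\Fl\delta(V)$ by its term $p=1$ is a shift of the chain complex of the Tits building $\mathcal T$ of $V$. So we must show that
$$H_*(\mathcal T_{hO(r)};\R^t)\longrightarrow H_*(O(r);\R^t)$$
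is zero. If $r=2$ the source vanishes, because the stabilizer of a line contains a central reflection.

Let $r\ge4$. By lemma \ref{lem:forms}, a nonzero class in the target is detected by an invariant form $\omega$ on $X=\prod_\tau X(V\otimes_\tau\C)$, for some finite set of embeddings $\tau:k\to\C$. We may take $\omega$ to be negated by reflections, so that it lies in the ideal generated by the forms $e_\tau$. A simplex of $\mathcal T$ is an orthogonal decomposition $V=W_1\oplus\cdots\oplus W_p$ with $p\ge2$. It determines a contractible submanifold $\prod_{\tau,i}X(W_i\otimes_\tau\C)$ of $X$, which shrinks when the decomposition is refined.

We claim that each $e_\tau$ vanishes on these submanifolds. It suffices to check this for $p=2$. The restriction of $e_\tau$ is then an invariant form which is negated by a reflection in either factor. On $X(W)$ a nonzero form negated by reflections has degree $\dim W-1$ or at least $\dim W+2$. So a nonzero restriction would have degree $r-2$ or at least $r+1$. But $e_\tau$ has degree $r-1$, which proves the claim.

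The homotopy colimit of these submanifolds maps equivariantly to $X$, and it is equivalent to $\mathcal T$. The cochain given by integrating $\omega$ pulls back to zero on it. So the class of $\omega$ vanishes on $\mathcal T_{hO(r)}$, and the class which it detects is not in the image.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:alg}]
Let $V=k^n$. Make $U\mapsto I_q(U)$ a functor on the subspaces of $V$ by sending every proper inclusion to zero. By lemma \ref{lem:I}(3), the projection $\Lambda^q_\Q\to I_q$ is a natural transformation. It induces an equivariant map
$$\Fl\Lambda^q_\Q(V)\longrightarrow\Fl I_q(V)=\bigoplus_{U\subseteq V}I_q(U)\otimes\Fl\delta(U^\perp).$$
On the graded pieces \eqref{eq:graded}, this map is an isomorphism on twisted $O(n)$-homology, by Shapiro's lemma, the K\"unneth theorem and lemma \ref{lem:I}(1). Hence so is the map itself. Proposition \ref{prop:K} now gives
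$$K_m(E^n_k)\cong\bigoplus_{a=1}^n\ \bigoplus_{q\ge1}\ \bigoplus_{j+i+q-a=m}H_j\big(O(a);I_q(k^a)^t\big)\otimes S_i(n-a).$$
By lemma \ref{lem:I}(2) we have $q=as$, and then $H_j(O(a);I_q(k^a)^t)=I_{as}(k^a)\otimes H_j(SO(a);\Q)^{(-1)^{s-1}}$. This is the first formula. In degree $0$ we must have $s=1$ and $i=j=0$. As $I_a(U)=\Lambda^a_kU$, the corresponding component is the map induced by $h_a$, and this is $\pm D_a$ by lemma \ref{lem:dehn}.

For the second formula, consider the algebra $\Theta_k=\bigoplus_rC_*(O(r);\Q^t)[-r]$. Just as in lemma \ref{lem:identify}(1), its bar construction has homology $\bigoplus_rS_*(r)$. By homotopy transfer, $\Theta_k$ is equivalent to an $A_\infty$-algebra structure $(m_2,m_3,\dots)$ on its homology. The bar construction of this $A_\infty$-algebra is the tensor coalgebra on $Y=\bigoplus_{r\ge1}Y_*(r)$, with a differential built from the $m_p$.

Suppose that some $m_p$ is nonzero on $Y^{\otimes p}$, and take $p$ minimal. Then the differential on $Y^{\otimes p}$ is just $m_p$, so a nonzero element of $Y$ is a boundary. This contradicts lemma \ref{lem:survive}. So the differential vanishes, and $\bigoplus_rS_*(r)$ is the tensor coalgebra on $Y$.
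\end{proof}

\begin{thebibliography}{99}

\bibitem{BGMMZ} A.~M. Bohmann, T.~Gerhardt, C.~Malkiewich, M.~Merling and I.~Zakharevich. A trace map on higher scissors congruence groups. \emph{Int. Math. Res. Not.}, 2024(18):12683--12710, 2024.

\bibitem{BW} A.~Borel and N.~Wallach. \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}. Second edition, Amer. Math. Soc., 2000.

\bibitem{BY} A.~Borel and J.~Yang. The rank conjecture for number fields. \emph{Math. Res. Lett.}, 1, 1994.

\bibitem{CZ} J.~Campbell and I.~Zakharevich. Hilbert's third problem and a conjecture of Goncharov. arXiv:1910.07112.

\bibitem{Cat} J.-L. Cathelineau. Scissors congruences and the bar and cobar constructions. \emph{J. Pure Appl. Algebra}, 181, 2003.

\bibitem{Dja} A.~Djament. Sur l'homologie des groupes unitaires \`a coefficients polynomiaux. \emph{J. K-Theory}, 10(1):87--139, 2012.

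\bibitem{DV} A.~Djament and C.~Vespa. Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 43, 2010.

\bibitem{Dup} J.~L. Dupont. \emph{Scissors congruences, group homology and characteristic classes}. World Scientific, 2001.

\bibitem{DS} J.~L. Dupont and C.-H. Sah. Homology of Euclidean groups of motions made discrete and Euclidean scissors congruences. \emph{Acta Math.}, 164, 1990.

\bibitem{FHT} Y.~F\'elix, S.~Halperin and J.-C. Thomas. \emph{Rational homotopy theory}. Springer, 2001.

\bibitem{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams. Cellular $E_k$-algebras. arXiv:1805.07184.

\bibitem{Gon} A.~B. Goncharov. Euclidean scissor congruence groups and mixed Tate motives over dual numbers. arXiv:math/0401354.

\bibitem{Jes} B.~Jessen. Zur Algebra der Polytope. \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II}, 1972.

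\bibitem{JT} B.~Jessen and A.~Thorup. The algebra of polytopes in affine spaces. \emph{Math. Scand.}, 43, 1978.

\bibitem{KKMMW} I.~Klang, J.~Kuijper, C.~Malkiewich, D.~Mehrle and T.~Wittich. Higher spherical scissors congruence I: Hopf algebra. arXiv:2509.18009.

\bibitem{KLMMS} A.~Kupers, E.~Lemann, C.~Malkiewich, J.~Miller and R.~J. Sroka. Scissors automorphism groups I: homological stability and K-theory. arXiv:2408.08081.

\bibitem{Mal} C.~Malkiewich. On higher scissors congruence. arXiv:2210.08082.

\bibitem{Sah} C.-H. Sah. \emph{Hilbert's third problem: scissors congruence}. Pitman, 1979.

\bibitem{Syd} J.-P. Sydler. Conditions n\'ecessaires et suffisantes pour l'\'equivalence des poly\`edres de l'espace euclidien \`a trois dimensions. \emph{Comment. Math. Helv.}, 40, 1965.

\bibitem{Zak12} I.~Zakharevich. Scissors congruence as $K$-theory. arXiv:1101.3833.

\bibitem{Zak17} I.~Zakharevich. On $K_1$ of an assembler. \emph{J. Pure Appl. Algebra}, 221, 2017.

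\end{thebibliography}

\end{document}
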